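\documentclass[a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{{\mathbb{T}^3}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\swapnumbers
\theoremstyle{plain}
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem*{thm1}{Theorem I}
\newtheorem*{thm2}{Theorem II}
\newtheorem*{thm3}{Theorem III}
\theoremstyle{definition}
\newtheorem{bemerk}[defn]{Remark}

\begin{document}

\title{Tonelli Lagrangian systems on the 3-torus\\ with polynomial orbit growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a Tonelli Lagrangian on the 3-torus at an energy above Ma\~n\'e's strict critical value. We prove that if the average number of orbit segments joining two points grows at most polynomially in time, then there is an invariant Lipschitz Lagrangian graph for every rotation vector. Equivalently, the absence of one such torus forces superpolynomial growth. No closeness to an integrable system and no non-degeneracy is assumed. As an application, a Riemannian 3-torus with polynomial growth and $C^2$ stable norm is flat.
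\end{abstract}

{\scriptsize \tableofcontents}

\section{Introduction and main results}

Let $L$ be a smooth Tonelli Lagrangian on a torus, with Euler-Lagrange flow $\phi^t$. Fix an energy level $\E_k$ with $k>c_0(L)$, where $c_0(L)$ is Ma\~n\'e's strict critical value. By an \emph{invariant torus} we mean a $\phi^t$-invariant subset of $\E_k$ whose Legendre transform is the graph of a closed Lipschitz 1-form. Does low dynamical complexity force invariant tori to exist?

In dimension two the answer is yes. If the topological entropy vanishes, there are invariant tori for all rotation vectors. This was shown by Angenent \cite{angenent} for twist maps, by Glasmachers and Knieper \cite{gk} for Riemannian metrics, and by Schr\"oder \cite{schroeder} for Tonelli Lagrangians. These results depend on the fact that curves separate the plane, so that minimizers are ordered.

On $\T=\R^3/\Z^3$ there is no such order, and even the basic theory of minimizers breaks down. In Hedlund's examples \cite{hedlund}, \cite{bangert}, the recurrent minimal geodesics have only finitely many directions. Chaotic orbits were found in such examples by Levi \cite{levi}. The methods of Mather \cite{mather} and Bernard \cite{bernard} give connecting orbits when the minimizing set is small in the sense of one-dimensional homology. They do not address, for instance, a minimizing set that misses only a family of small cells.

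We obtain the conclusion of the two-dimensional theorem on $\T$, with complexity measured as follows. Let $n_T(x,y)$ be the number of orbit segments in $\E_k$ of duration at most $T$ from $x\in\T$ to $y\in\T$. We say that the flow has \emph{polynomial growth} if there is $d$ such that
\[ \int_{\T\times\T} n_T(x,y)\,dx\,dy \le T^d \qquad \text{for all large } T. \]
For Riemannian metrics, the exponential growth rate of this integral is the topological entropy, by a theorem of Ma\~n\'e \cite{mane}. Related polynomial invariants are studied in \cite{fls} and \cite{bl}. In the following, $\alpha$ is Mather's $\alpha$-function.

\begin{thm1}
Let $L$ be a Tonelli Lagrangian on $\T$ and $k>c_0(L)$. If the flow in $\E_k$ has polynomial growth, then each extreme point of the convex set $\{\alpha\le k\}\subset H^1(\T,\R)$ is the cohomology class of an invariant torus. In particular, for each $h\in\R^3-\{0\}$ some invariant torus carries a minimizing measure with rotation vector in $\R_{>0}h$.
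\end{thm1}

The product of a pendulum with a free motion shows that the other boundary points of $\{\alpha\le k\}$ need not carry tori.

As in \cite{schroeder}, it is enough to treat a Finsler metric $F$, which need not be reversible. Let $\sigma$ be its stable norm. We call $h\neq 0$ \emph{regular} if $\sigma$ is differentiable at $h$ and $c=d\sigma(h)$ satisfies
\begin{equation}\label{regular}
\sigma(h+v)\le c(h+v)+O(|v|^2), \qquad v\to 0.
\end{equation}
Almost every $h$ is regular, by Alexandrov's theorem on convex functions. Theorem I follows by a limit argument from the next result.

\begin{thm2}
Let $F$ be a Finsler metric on $\T$ with polynomial growth, let $h$ be regular and $c=d\sigma(h)$. Then through each point of $\T$ there are non-contractible closed curves $\gamma$ for which $l_F(\gamma)-c([\gamma])$ is arbitrarily small. Thus the Aubry set of $c$ projects onto $\T$.
\end{thm2}

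It is an open problem whether a Riemannian 3-torus with euclidean stable norm is flat. Marques, Neves and Sun \cite{mns} proved this near flat metrics. We get a global statement under the growth assumption.

\begin{thm3}
If a Finsler metric on $\T$ has polynomial growth and its stable norm is $C^2$ outside the origin, then it has no conjugate points. If the metric is Riemannian, it is flat.
\end{thm3}

\begin{bemerk}
\begin{itemize}
\item[(i)] Polynomial growth is a stronger hypothesis than vanishing entropy. We do not prove theorem I under the weaker hypothesis, and we do not treat dimensions above three.
\item[(ii)] The hypothesis allows hyperbolic orbits and conjugate points. An example is $L=\sum_i (v_i^2/2-V_i(x_i))$ with analytic $V_i$. Here an orbit segment is described by three partial energies, some signs and three integers of size $O(T)$. The resulting equations are definable in an o-minimal structure \cite{clr}, so $n_T=O(T^3)$ almost everywhere.
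\end{itemize}
\end{bemerk}

The proof of theorem II has three parts. In section \ref{sec two} we exclude Hedlund's phenomenon by finding two almost minimal loops with independent classes through one point. In section \ref{sec four} we use linking numbers to upgrade them to four loops of equal duration which span the homology. In section \ref{sec words} we study random words in these loops. Polynomial growth forces many homotopies between such words, and we show that these homotopies cannot all avoid a given point.

\section{Definitions, basic properties and notation}

\subsection{Finsler metrics and weak KAM theory}

By \cite{cipp}, for $k>c_0(L)$ the Legendre transform of $\E_k$ becomes, after translation by a closed 1-form, the unit cotangent bundle of a Finsler metric $F$. The two flows agree up to a time change, which is bounded above and below. So polynomial growth passes to $F$.

We lift $F$ to $\R^3$ and write $l_F,d_F$ for length and distance, and $|.|$ for the euclidean norm. Set
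\[ \sigma(h)=\lim_{T\to\infty} d_F(0,Th)/T, \qquad \BB=\{c\in(\R^3)^*: c\le\sigma\}. \]
The set $\{\alpha\le k\}$ is a translate of $\BB$. A function $u:\R^3\to\R$ is \emph{$c$-dominated} if
\[ u(x+m)=u(x)+c(m), \quad u(y)-u(x)\le d_F(x,y) \qquad \forall x,y\in\R^3,\ m\in\Z^3. \]
For $c\in\BB$, an example is $u(x)=\inf_m (d_F(m,x)+c(m))$. A curve $\gamma:\R\to\R^3$ is \emph{calibrated} if $u(\gamma(t))-u(\gamma(s))=l_F(\gamma[s,t])=t-s$ for all $s\le t$.

\begin{prop}[cf. \cite{fathi}, \cite{sorrentino}]\label{wkam}
Let $c\in\partial\BB$ and let $u$ be $c$-dominated. Suppose that each point lies on a calibrated curve. Then $u$ is $C^{1,1}$, and $du$ is the Legendre transform of the velocities of these curves. The velocities form an invariant torus of class $c$. For each $h$ with $c(h)=\sigma(h)=1$, this torus carries a minimizing measure with rotation vector $h$.
\end{prop}

\noindent{\bf Notation.} Until the end of section \ref{sec words}, $F$ has polynomial growth, $h$ is regular, $c=d\sigma(h)$, and $u$ is $c$-dominated. The letter $C$ denotes large constants, which are independent of the large parameters $N,R$.

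Curves are rectifiable, and we identify curves in $\T$ with their lifts. The \emph{displacement} $[\gamma]\in\R^3$ is the endpoint of $\gamma$ minus its initial point. A \emph{loop} is a closed curve in $\T$, so its displacement is its class in $\Z^3$. The \emph{cost} of a curve from $x$ to $y$ is
\[ A(\gamma)=l_F(\gamma)-u(y)+u(x)\ge 0. \]
The cost is additive and invariant under $\Z^3$. It equals $l_F(\gamma)-c([\gamma])$ for loops, and in general it does so up to a bounded error. A straight segment of euclidean length $r$ costs at most $Cr$. All homotopies fix the endpoints.

\subsection{Counting homotopy classes}

The growth assumption is used only through the next lemma. This kind of Morse-theoretic estimate is standard; cf. \cite{ggm} for the persistence viewpoint. Spaces of curves carry the $C^0$-topology, and their homology has rational coefficients.

\begin{lemma}\label{count}
There is $D$ such that the following holds for all large $N$, all $x,y\in\R^3$ and $a\le N$. Let $\Omega(a)$ be the space of curves from $x$ to $y+\Z^3$ with $A(\gamma)<a$ and $|[\gamma]|\le N$. Then the map $H_*(\Omega(a))\to H_*(\Omega(a+1/N))$ has rank at most $N^D$. In particular, $\Omega(a)$ meets at most $N^D$ path components of $\Omega(a+1/N)$.
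\end{lemma}

\begin{proof}
All curves in question have length at most $CN$. By polynomial growth and Sard's theorem, there are distinct non-conjugate points $x',y'\in\T$ within distance $1/(CN)$ of $x,y$, such that $n_{CN}(x',y')\le N^D$. Attach short segments to the curves. Up to homotopy, the inclusion then factors through a disjoint union of strict sublevel sets of the length, on spaces of curves from $x'$ to distinct lifts of $y'$. By the Morse inequalities, the total Betti number of such a sublevel set is at most the number of geodesics in it; cf. \cite{milnor} and, for Finsler metrics, \cite{cjm}. The choice of topology is irrelevant here, since compact families of curves can be deformed into broken geodesics without increasing length.
\end{proof}

\subsection{Arcs and loops of small cost}

\begin{defn}
An \emph{$R$-loop of order $\kappa$} is a loop with non-zero class, cost at most $1/R$ and length at most $R^\kappa$.
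\end{defn}

\begin{lemma}\label{arcs}
Let $R$ be large and let $\nu$ be a unit covector with $\nu(h)\ge0$. Then there is an arc of cost at most $1/R$ and length at most $R^5$ such that $\nu([\gamma])=R$, and $\nu([\gamma'])\ge0$ for all initial parts $\gamma'$ of $\gamma$.
\end{lemma}

\begin{proof}
Let $v$ be the unit vector with $\nu(v)=1$ and let $\e=R^{-3}$. By \eqref{regular}, a shortest curve from $0$ to $T(h+\e v)$ costs at most $CT\e^2$ if $T$ is large. Its length is at most $CT$. For $1\le i\le T\e/R$, consider the first time at which $\nu=iR$, and the last time before it at which $\nu=(i-1)R$. The arcs between these times do not overlap. Their average cost is at most $C\e R$ and their average length is at most $CR/\e$. So one of them satisfies both bounds.
\end{proof}

\begin{lemma}\label{recur}
Let $R$ be large and $A(\gamma)\le 1/(2R)$.
\begin{itemize}
\item[(i)] Each subarc of length $R^4/2$ meets an $R$-loop of order $4$.
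\item[(ii)] Up to an error of at most $R^4$, the vector $[\gamma]$ is a sum of classes of loops of cost at most $1/R$. Each of these loops is a subarc of $\gamma$, closed by a segment of length at most $1$.
\end{itemize}
\end{lemma}

\begin{proof}
Cover $\T$ by $CR^3$ closed cubes, so small that segments in them cost at most $1/(2R)$.

(i) Mark points at unit spacing along the subarc. Two of them lie in one cube, and we close the arc between them. The cost of this loop is less than its length, so its class is non-zero.

(ii) Choose a cube containing the initial point, follow $\gamma$ until its last visit to this cube, and close this arc. Then advance by length one and repeat. No cube is used twice.
\end{proof}

\section{Two independent loops}\label{sec two}

\begin{prop}\label{two}
There is $\kappa$ such that, for arbitrarily large $R$, two $R$-loops of order $\kappa$ have a common point and linearly independent classes.
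\end{prop}

\noindent{\bf Assumption.} In this section we suppose that the proposition is false. Then for every $\kappa$ and all large $R$, two $R$-loops of order $\kappa$ with a common point have classes on the same ray. (Opposite rays do not occur, since $c$ is positive on these classes.) We restrict $R$ to powers of $2$.

We show first that curves of bounded cost change direction only rarely. Then we use polynomial growth to create additional changes at almost no cost.

\subsection{The cone of directions}

A ray is an \emph{$R$-type} of $x\in\T$ if it contains the class of an $R$-loop of order $4$ through $x$. Let $\Sigma(R)$ be the finite set of all $R$-types. A $2R$-loop of order $4$ either is an $R$-loop of order $4$ or meets one, by lemma \ref{recur} (i). Hence $\Sigma(2R)\subset\Sigma(R)$ for large $R$, and $\Sigma(R)$ is eventually a fixed set $\Sigma$. Let $\Phi$ be the convex cone spanned by $\Sigma$.

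\begin{lemma}\label{cone}
Fix $a,\kappa$ and let $R$ be large. If $A(\gamma)\le a$ and $l_F(\gamma)\le R^\kappa$, then $[\gamma]$ lies within distance $R^6$ of the cone spanned by the $R$-types of the points of $\gamma$. Moreover, $\Phi$ is a three-dimensional polyhedral cone containing no line.
\end{lemma}

\begin{proof}
Cut $\gamma$ into at most $2aR+1$ pieces of cost at most $1/(2R)$, and apply lemma \ref{recur} (ii). Each resulting loop with non-zero class either has order $4$ or meets an $R$-loop of order $4$ at a point of $\gamma$. In both cases its ray is an $R$-type of a point of $\gamma$. This proves the first claim.

If a unit covector vanished on $\Phi$, lemma \ref{arcs} with parameter $R^7$ would contradict the first claim. Finally, $c$ is positive on all rays of $\Sigma$.
\end{proof}

We represent each edge of $\Phi$ by a primitive vector $m\in\Z^3$. Let $m_1,m_2$ be the two neighboring edges, and let $(\xi_0,\xi_1,\xi_2)$ be the coordinates in the basis $(m,m_1,m_2)$. Checking on the edges, we find that on $\Phi$
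\[ \xi_j\ge0, \qquad \xi_0\ge -C\xi_j \qquad (j=1,2). \]
The linear function $\varphi_m=\xi_1+\xi_2$ vanishes on $\Phi$ only along the edge $m$.

Fix a number $a$, to be chosen at the end of the section. We call a curve \emph{admissible} if it has cost at most $a$ and length at most $R^{47}$. Below, the constants $C$ and $O(.)$ do not depend on $a$, but the lower bound for $R$ does. Apply lemma \ref{cone} with a parameter close to $R^{1/100}$. It shows that each subarc of an admissible curve has displacement within $R^{1/10}$ of $\Phi$. So if $w\ge R^{1/10}$ and $X$ precedes $Y$ on an admissible curve, then
\begin{equation}\label{mono}
\xi_j(Y-X)\ge -Cw, \qquad \xi_0(Y-X)\ge -C|\xi_j(Y-X)|-Cw \qquad (j=1,2).
\end{equation}

\begin{defn}
An \emph{$(\ell,w)$-stretch of type $m$} is an arc with $\xi_0([\gamma])\ge\ell$ on which $\xi_1$ and $\xi_2$ each vary by at most $w$. An \emph{$(\ell,w)$-block of type $m$} is an arc which begins with such a stretch and has $\varphi_m([\gamma])\ge\ell$. The \emph{level} of a stretch or block is the value of $\varphi_m$ at its initial point.
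\end{defn}

\begin{lemma}\label{few}
Fix $\theta>0$, let $R$ be large and $R^{1/10}\le w\le R$. If an admissible curve contains $(R^6,w)$-stretches of type $m$ whose levels differ pairwise by at least $5w$, then their number is less than $R^\theta$.
\end{lemma}

\begin{proof}
We may assume $\theta<1$. Let $r$ be a power of $2$ within a factor $2$ of $R^{\theta/6}$. On the cone spanned by the rays of $\Sigma$ other than that of $m$, we have $|v|\le C\varphi_m(v)$. So by lemma \ref{cone}, each stretch contains a point of $r$-type $m$.

Cut the curve into at most $2ar+1$ pieces of cost at most $1/(2r)$, and use $Cr^3$ cubes as in lemma \ref{recur}. If there were $R^\theta$ stretches, two of the chosen points would lie in the same piece and the same cube. The arc between them closes to a loop of cost at most $1/r$ with $\varphi_m\neq0$. This is an $r$-loop of bounded order through a point of $r$-type $m$, contradicting the assumption.
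\end{proof}

\subsection{Creating a new block}

For each edge $m$ choose an $R^9$-loop of order $4$ with class on this edge. We call its complete lifts to $\R^3$ \emph{fences of type $m$}. Applying \eqref{mono} to one period shows that a fence stays within distance $O(R^{1/10})$ of a line parallel to $m$.

The next lemma says that a stretch cannot be moved away without meeting a fence, and that meeting a fence produces a block. In the next two lemmas, $R$ is large and
\begin{equation}\label{range}
R^7\le\ell\le R^8, \qquad R^{1/10}\le w\le R^{1/5}.
\end{equation}

\begin{lemma}\label{gates}
Let $\gamma_s$, $s\in[0,1]$, be a homotopy of admissible curves. Suppose that $\gamma_0$ contains $n$ non-overlapping $(\ell,w)$-blocks. Then one of the following holds.
\begin{itemize}
\item[(a)] For each of these blocks, $\gamma_1$ contains an $(\ell/10,Cw)$-stretch of the same type and, up to $Cw$, the same level.
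\item[(b)] One can insert into some $\gamma_s$ a loop of cost at most $C/R$ and length at most $CR^{44}$, such that the resulting curve contains $n+1$ non-overlapping $(\ell/C,Cw)$-blocks.
\end{itemize}
\end{lemma}

\begin{proof}
\underline{Step 1} (gates). Consider the $i$-th block, of type $m$, and put the origin of the coordinates at its initial point. Let $S_i$ be its initial part, up to the first time at which $\xi_0=\ell$. For $t\in\{\ell/3,2\ell/3\}$ choose two fences of type $m_2$, differing by a multiple of $m_1$, such that
\begin{itemize}
\item both lie in a region $\{|\xi_0-t|\le Cw,\ |\xi_1|\le Cw\}$;
\item $\xi_1\le-2w$ on one of them, and $\xi_1\ge 2w$ on the other.
\end{itemize}
We call the ruled strip between them a \emph{gate}. Exchanging the indices $1,2$ gives two more gates.

By \eqref{mono}, a point of $\gamma_0$ with $\xi_1=O(w)$ has $\xi_0\le O(w)$ if it precedes $S_i$, and $\xi_0\ge\ell-O(w)$ if it follows $S_i$. Hence only the part $S_i$ of $\gamma_0$ meets the gate. This part stays in $\{|\xi_1|\le w\}$, so it misses the two fences. Straightening $S_i$ and the gate shows that their intersection number is $\pm1$. The same holds for the gates with the indices exchanged.

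Let $s_*$ be the first parameter for which $\gamma_s$ meets a fence chosen for one of the blocks. If there is none, set $s_*=1$. By homotopy invariance and compactness, $\gamma_s$ meets all gates for $s\le s_*$.

\underline{Step 2} (the stretches persist). For $s\le s_*$ and $j=1,2$, we have points $P_j,Q_j$ on $\gamma_s$ with $\xi_j=O(w)$ and
\[ \xi_0(P_j)=\ell/3+O(w), \qquad \xi_0(Q_j)=2\ell/3+O(w). \]
Suppose that a point $X$ of $\gamma_s$ lies within distance $\ell/C$ of $O_i=(\ell/2,0,0)$, with $C$ large. By \eqref{mono}, $P_1,P_2$ precede $X$, and $Q_1,Q_2$ follow it. Between the later of $P_1,P_2$ and the earlier of $Q_1,Q_2$, both $\xi_1$ and $\xi_2$ are then $O(w)$, again by \eqref{mono}. In particular, $\gamma_s$ passes within $O(w)$ of $O_i$.

Since $w$ is much smaller than $\ell$, continuity in $s$ shows that the supposition holds for all $s\le s_*$. So $\gamma_{s_*}$ contains an $(\ell/10,Cw)$-stretch $S_i'$, along which $\xi_0$ runs from $\ell/2$ to $3\ell/5$, and which stays within $O(w)$ of $S_i$. The function $c$ increases by at least $\ell/C$ from $S_i'$ to $S_{i+1}'$, and it is increasing along admissible curves up to $O(w)$. Thus the $S_i'$ are disjoint and occur in the original order. If no fence is met, we have (a).

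\underline{Step 3} (insertion). Suppose that $\gamma_{s_*}$ meets a fence of the $i$-th block at $X$. By symmetry, let the fence have type $m_2$ and parameter $t$. By \eqref{mono}, as in step 1, $X$ lies between $S_{i-1}'$ and $S_i'$ if $t=\ell/3$, and between $S_i'$ and $S_{i+1}'$ if $t=2\ell/3$. Here the endpoints of the curve stand for $S_0'$ and $S_{n+1}'$.

Insert $2\lceil\ell\rceil$ periods of the fence at $X$. Their cost and length are as claimed. Cut the new curve at the initial points of $S_1',\dots,S_n'$ and at the middle of the insertion. Each of the $n+1$ arcs following a cut begins with an $(\ell/10,Cw)$-stretch. It remains to check that the corresponding function $\varphi$ increases by at least $\ell/C$ on each arc.

For an arc not involving the insertion, the increase is at least $\ell-O(w)$. This follows by comparison with the original block and \eqref{mono}. For the other arcs, note that $\varphi_{m_2}(X)$ agrees up to $O(w)$ with the value of $\varphi_{m_2}$ at a point of $S_i$ with $\xi_0=t$.
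\begin{itemize}
\item On the arc starting in the middle of the insertion, $\varphi_{m_2}$ increases by at least $\varphi_{m_2}(m)\,\ell/6-O(w)$.
\item Let the arc ending there have type $m'$. If $m'\ne m_2$, the first half of the insertion contributes at least $\ell\varphi_{m'}(m_2)$, and the rest contributes at least $-O(w)$. If $m'=m_2$, the arc comes from block $i-1$, and $\varphi_{m_2}(X)$ exceeds its level by at least $\ell-O(w)$.
\end{itemize}
This proves (b).
\end{proof}

\begin{lemma}\label{split}
There are constants $n_*$ and $C_*\ge2$, independent of $a$, with the following property. Let $\gamma$ have cost at most $a-1$ and length at most $R^{46}$, and let it contain $n_*$ non-overlapping $(\ell,w)$-blocks. Then some curve with the same endpoints in $\T$ contains $n_*+1$ non-overlapping $(\ell/C_*,C_*w)$-blocks, has cost at most $A(\gamma)+R^{-1/3}$, and has length at most $l_F(\gamma)+R^{45}$.
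\end{lemma}

\begin{proof}
Fix an integer $p>192D$, and let $n_*$ be $p+1$ times the number of edges of $\Phi$. Then $p+1$ of the blocks have a common type $m$. By lemma \ref{cone}, each of the first $p$ of them contains, after its initial stretch, a point with an $R$-type other than $m$. So an $R$-loop of order $4$ is attached there, and its class $\mu_i$ satisfies $\varphi_m(\mu_i)\ge 1/C$.

For integers $0\le j_1,\dots,j_p<R^{1/2}$, let $\gamma^j$ be obtained by inserting $j_i$ copies of the $i$-th loop. We lift all these curves with the same initial point. Each still contains $n_*$ non-overlapping $(\ell,w)$-blocks. Apply lemma \ref{count} with $N=R^{48}$. It gives a set $J$ of at least $R^{p/2-48D}>R^{p/4}$ indices, whose curves are mutually homotopic through curves of cost at most $A(\gamma)+(p+1)R^{-1/2}$. These homotopies consist of admissible curves.

Fix $j^0\in J$ and apply lemma \ref{gates} to the homotopies from $\gamma^j$ to $\gamma^{j^0}$, for $j\in J$. If (b) occurs once, we are done. Suppose that (a) always holds. By lemma \ref{few}, the levels of all $(\ell/10,Cw)$-stretches of type $m$ in $\gamma^{j^0}$ are covered by $R^{1/30}$ intervals of length $O(w)$. The level of the $(i+1)$-th chosen block of $\gamma^j$ lies within $O(w)$ of this set. This level is a constant plus
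\[ j_1\varphi_m(\mu_1)+\dots+j_i\varphi_m(\mu_i). \]
So, given $j_1,\dots,j_{i-1}$, there are at most $CwR^{1/30}\le R^{1/4}$ possible values of $j_i$. Hence $\#J\le R^{p/4}$, a contradiction.
\end{proof}

\begin{proof}[Proof of \ref{two}]
Concatenate pieces of fences of two alternating types, each with $2R^8$ periods, using segments of bounded length. We get a curve of length $O(n_*R^{44})$ and cost at most $Cn_*$, which contains $n_*$ non-overlapping $(R^8,CR^{1/10})$-blocks. Set $a=Cn_*+2$.

Given a curve with $n\ge n_*$ blocks, apply lemma \ref{split} to $\lfloor n/n_*\rfloor$ non-overlapping subarcs. This multiplies the number of blocks by a factor between $1+1/(2n_*)$ and $2$, and replaces $(\ell,w)$ by $(\ell/C_*,C_*w)$. Repeat this $i$ times, where $i$ is maximal with $C_*^i\le R^{1/20}$.

Throughout, \eqref{range} holds. The lemma is applied at most $n_*R^{1/20}$ times, so the cost stays below $a-1$ and the length below $R^{46}$. The final number of blocks is at least a fixed positive power of $R$. By \eqref{mono}, non-overlapping blocks of one type have levels differing by at least $\ell-O(w)$. This contradicts lemma \ref{few}.
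\end{proof}

\section{Loops of equal duration}\label{sec four}

Fix a primitive integer covector $\tau$ whose direction is close to that of $c$. Since $c([\gamma])=l_F(\gamma)-A(\gamma)+O(1)$ and $|[\gamma]|\le Cl_F(\gamma)$, we have
\begin{equation}\label{time}
\tau([\gamma])\ge l_F(\gamma)/C-C \qquad\text{if } A(\gamma)\le1.
\end{equation}
In the same way, $\tau$ is positive on the classes of $R$-loops for large $R$. We think of $\tau$ as time.

\begin{prop}\label{four}
There is $\kappa$ such that, for arbitrarily large $R$, there are four $R$-loops of order $\kappa$ with a common base point and classes
\[ \mu,\quad \mu+e_1,\quad \mu+e_2,\quad \mu+e_1+e_2, \]
where $e_1,e_2\in\ker\tau$ are linearly independent.
\end{prop}

\begin{lemma}\label{merge}
Fix $\kappa\ge1$, let $R$ be large and $1/R\le\e\le1$. Let $a,b,\lambda$ be loops with linearly independent classes, each of cost at most $\e$ and length at most $R^\kappa$. Suppose that $a,b$ are based at $x_0$. Then among the loops at $x_0$ of cost at most $C\e\log R$ and length at most $R^{\kappa+1}$, one contains $\lambda$, and one has class outside the span of $[a],[b]$.
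\end{lemma}

\begin{proof}
It suffices to find a loop at $x_0$ which meets $\lambda$ and satisfies these bounds with room to spare. We can then use this loop with and without $\lambda$ inserted. We may assume that $a,b$ miss $\lambda$.

There are $2^n$ words of length $n$ in $a,b$. For $n=\lceil C\log R\rceil$, lemma \ref{count} shows that two distinct words are homotopic through loops of cost at most $(n+1)\e$. These loops have length $O(nR^\kappa)$. The two words are distinct monotone paths in the square grid $\Z[a]+\Z[b]$. As a 1-cycle, their difference is therefore $P\cdot\square$, where $\square$ is the lift of $aba^{-1}b^{-1}$ and $P$ is a non-zero Laurent polynomial in two variables.

The complete lifts of $\lambda$ are indexed by $\Z^3/\Z[\lambda]$. The linking numbers of $\square$ with them form a finitely supported function $f$ on this set. The sum of its values is $\pm\det([a],[b],[\lambda])\ne0$. The finitely supported functions form a free module over the Laurent polynomials, so $Pf\ne0$. Hence the homotopy meets $\lambda$.
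\end{proof}

\begin{proof}[Proof of \ref{four}]
\underline{Step 1} (closing arcs at one base point). Let $a,b$ be loops from proposition \ref{two}, based at $x_0$. Let $\nu$ be a unit covector vanishing on $[a],[b]$, with $\nu(h)\ge0$. Apply lemma \ref{arcs} with parameter $R^5$, and then lemma \ref{recur} (ii). This gives an $R$-loop of order $26$ on whose class $\nu$ is non-zero. By lemma \ref{merge}, we get three loops at $x_0$ with independent classes.

Any non-zero vector completes two of these classes to a basis. So by lemma \ref{merge} again, each $R$-loop of order $4$ is part of a loop at $x_0$ of cost at most $C(\log R)^2/R$ and length $R^{O(1)}$.

Now let $A(\gamma)\le1/(2R)$. If $l_F(\gamma)>R^4$, lemma \ref{recur} (i) lets us connect a point near each end of $\gamma$ with $x_0$. If $\gamma$ is shorter, we use the constant loop. In both cases we obtain a loop $\hat\gamma$ at $x_0$ with
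\[ A(\hat\gamma)\le C(\log R)^2/R, \quad |[\hat\gamma]-[\gamma]|\le R^{\kappa'}, \quad l_F(\hat\gamma)\le l_F(\gamma)+R^{\kappa'}, \]
where $\kappa'$ is fixed.

\underline{Step 2} (equal duration). Let $\nu$ be a unit covector with $\nu(h)=0$. We construct two loops at $x_0$ with equal values of $\tau$ and different values of $\nu$.

Set $H=R^{2\kappa'+1}$ and let $\gamma^\pm$ be the arcs from lemma \ref{arcs} for $\pm\nu$ and the parameter $H$. Changing the sign of $\nu$ if necessary, assume $t_0:=\tau([\gamma^+])\le\tau([\gamma^-])$. Let $\gamma^\pm_t$ be the shortest initial part of $\gamma^\pm$ with $\tau([\gamma_t^\pm])=t$. Consider
\[ g(t)=\nu([\gamma^+_t])+\nu([\gamma^-_{t_0-t}]), \qquad 0\le t\le t_0. \]
Then $g(0)\le0$. By \eqref{time}, $g(t_0)\ge H-C$, and $g$ varies by at most $C$ on intervals of length one. Thus, on the loops $\hat\gamma^+_t*\hat\gamma^-_{t_0-t}$, the covector $\nu$ takes at least $H/(CR^{\kappa'})$ values. On the same loops, $\tau$ takes at most $CR^{\kappa'}$ values. So two of them are as required.

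\underline{Step 3.} Step 2 gives two loops whose classes differ by some $e_1\in\ker\tau-\{0\}$. Repeating it with $\nu(h)=\nu(e_1)=0$ gives a second pair, with an independent difference $e_2\in\ker\tau$. Concatenate one loop from each pair. The four resulting loops have cost at most $R^{-1/2}$ and length $R^{O(1)}$. They share one value of $\tau$, which is positive, so their classes are non-zero. Finally, rename $R^{1/2}$ as $R$.
\end{proof}

\section{Random words, proof of theorem II}\label{sec words}

\noindent{\bf Assumption.} In this section we suppose that there are $z\in\T$ and $\delta>0$ such that each non-contractible loop through $z$ costs at least $\delta$. Let $Z\subset\R^3$ be the set of lifts of $z$.

We call the four loops from proposition \ref{four} \emph{letters}, and write $x_0$ for their base point. Set $\Lambda=\Z e_1+\Z e_2$, which we identify with $\Z^2$. The parameter $R$ tends to infinity through values allowed by the proposition, and $n_0=\lfloor R^{1/4}\rfloor$.

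Two words with $n\le n_0$ letters each are \emph{equivalent} if they are homotopic through curves of cost less than $(n+2)/R$. We write $\la W\ra$ for the equivalence class of $W$. By lemma \ref{count}, for each $n$ there are at most $G$ classes, where $G$ is a fixed power of $R$. If such a homotopy is applied to a part of a word with at most $3n_0$ letters, the total cost stays below $R^{-1/2}$. In particular, the homotopy avoids $Z$.

\subsection{Closed homotopies}

The next lemma takes products of translates of one class. This idea occurs in Milnor's work on the growth of groups \cite{milnor2}; for loop spaces, cf. \cite{fs}.

\begin{lemma}\label{nolink}
Consider a circle of loops at $x_0$, all of cost less than $R^{-1/2}$, with class $m$ satisfying $0<|m|\le R^{\kappa+1}$. If $R$ is large, the 2-cycle swept out in $\R^3$ has linking number zero with each point of $Z$.
\end{lemma}

\begin{proof}
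Let $f$ be the finitely supported function on $Z$ given by the linking numbers, and suppose $f\ne0$. Concatenating $n=\lceil C\log R\rceil$ independent copies of the family gives a map from $(S^1)^n$ to the loops of class $nm$ and cost less than $\delta/2$.

For $y\in Z$, linking with $y$ defines a cohomology class of degree one on the space of loops of class $nm$ and cost less than $\delta$. On the $i$-th circle, these classes evaluate to the translate of $f$ by $(i-1)m$. The $n$ translates are linearly independent. So the pulled back classes span $H^1((S^1)^n)$, and they generate the whole cohomology ring. The map from $(S^1)^n$ thus has rank $2^n$ in homology. For large $C$ this contradicts lemma \ref{count} with $N=R^{\kappa+2}$.
\end{proof}

\subsection{The choice of a scale}

From now on, letters are chosen independently and uniformly. We measure the size of classes by Shannon entropy, as is customary for random walks on groups \cite{kv}. We write $H$ for entropy and $I$ for mutual information.

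Mutual information is the mean of a logarithmic likelihood ratio $\iota$, and $e^{-\iota}$ has mean at most $1$. So the negative part of $\iota$ has mean at most $1$, and Markov's inequality gives
\begin{equation}\label{tail}
\PP\big(\iota>8(I+1)\big)\le 1/8 .
\end{equation}
The same holds for conditional mutual information.

We consider words of the form
\[ \omega = P\,U\,M^-B\,M^+\,V\,Q . \]
Here $M^-,B,M^+$ have $s$ letters each, and $PUM^-$, $M^+VQ$ have $n_0$ letters each. Set
\[ M=M^-BM^+, \qquad W=UMV, \qquad Y=\big(\la PUM^-\ra,\la M^+VQ\ra\big). \]
Words with the same $B$ and $Y$ are homotopic with $B$ held fixed. Replacing $W$ by an equivalent word with the same middle part $M$ may translate $B$. The position of $B$ within $W$ is recorded by
\[ \vartheta(W)=[U]-(\#\text{letters of }U)\,\mu\in\Lambda . \]
We want a scale at which $Y$ says little about $W$, and $\la W\ra$ says little about $\vartheta$.

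\begin{lemma}\label{scale}
There is a constant $\rho\ge1$ such that, for large $R$, we can choose $s\ge R^{1/8}$, the lengths of $U,V$ and a value of $M$ as follows. The word $W$ has at most $n_0$ letters. Conditionally on $M$, with probability at least $1/2$ the word $\omega$ satisfies
\begin{itemize}
\item[(G1)] $\PP(W\,|\,Y)\le\rho\,\PP(W)$,
\item[(G2)] $\PP(\vartheta\,|\,\la W\ra)\le s^{-4/5}$, and $\vartheta$ lies within $s^{3/5}$ of its mean in $\Z^2$.
\end{itemize}
Here the probabilities are conditioned on $M$ and evaluated at the values taken at $\omega$.
\end{lemma}

\begin{proof}
Fix an integer $\lambda$ with $G^{8/\lambda}\le R^{1/80}$. Let $I^-(n)$ be the mutual information between the class of a random word with $n_0$ letters and its last $n$ letters. Define $I^+(n)$ in the same way with the first $n$ letters. Both are non-decreasing and at most $\log G=O(\log R)$.

Between $R^{1/8}$ and $n_0$ there is room for a geometric progression with ratio $4\lambda$ and at least $\log R/C$ terms. So for some $s$ with $R^{1/8}\le s\le n_0/(4\lambda)$, and a constant $K$,
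\[ I^-(4\lambda s)-I^-(s)+I^+(4\lambda s)-I^+(s)\le K. \]

Let $W$ have $4\lambda s$ letters, divided into $\lambda$ groups of $4s$ letters. By the chain rule, one group has mutual information at most $(\log G)/\lambda$ with $\la W\ra$, conditionally on the word $U_1$ preceding it. Write this group as $U_0M$, where $U_0$ has $s$ letters, and set $U=U_1U_0$. This fixes the lengths of $U$ and $V$.

The parts of $\omega$ before and after $B$ are independent. Hence
\[ I(W;Y\,|\,M)=I(U;\la PUM^-\ra\,|\,M^-)+I(V;\la M^+VQ\ra\,|\,M^+)\le K. \]
By \eqref{tail}, (G1) with $\rho=e^{8(K+1)}$ fails with probability at most $1/8$.

The two coordinates of $\vartheta$ are independent binomial variables, with between $s$ and $4\lambda s$ trials. So $H(\vartheta)\le\log s+C$, and each value has probability at most $C/s$. On the other hand,
\[ H(\vartheta\,|\,\la W\ra,M)\ge H([U_0]\,|\,\la W\ra,M,U_1)\ge\log s-C-(\log G)/\lambda. \]
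Thus $I(\vartheta;\la W\ra\,|\,M)\le(\log G)/\lambda+C$. By \eqref{tail}, outside probability $1/8$,
\[ \PP(\vartheta\,|\,\la W\ra,M)\le CG^{8/\lambda}/s\le s^{-4/5}. \]
The second part of (G2) fails with probability $o(1)$. So both conditions hold with probability at least $1/2$, and the same is true conditionally on some value of $M$.
\end{proof}

We fix this $M$ and condition everything on it. Let $\G$ be the set of words $\omega$ satisfying (G1) and (G2).

\subsection{Moves}

A \emph{move} is a pair $T=(W,W')$ of equivalent words of the above form. Its \emph{shift} is $e(T)=\vartheta(W')-\vartheta(W)\in\Lambda$. Condition (G2) depends only on $W$, so we can define a measure on moves by
\[ \eta(W,W')=\PP(W)\,\PP(W'\,|\,\la W\ra)\cdot\mathbf 1\{W' \text{ satisfies (G2)}\}. \]
Its total mass is at most $1$. A line contains at most $Cs^{3/5}$ lattice points of a disc of radius $s^{3/5}$. Therefore
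\begin{equation}\label{line}
\eta\{e(T)\in g\}\le\zeta:=s^{-1/10} \qquad\text{for each affine line } g.
\end{equation}

Let $B_0$ be the lift of $B$ starting at $x_0+n_0\mu$. In each word $\omega$, lifted from $x_0$, the part $B$ is a $\Lambda$-translate of $B_0$. Choose $z_0\in Z$ such that $\tau(z_0)$ is within $1$ of the mean of the values of $\tau$ at the ends of $B_0$. Set
\[ E=\{x\in\R^3: |\tau(x)-\tau(z_0)|\ge1\}. \]
By \eqref{time}, a curve of cost at most $1$ lies in $E$ if it ends at the initial point of a $\Lambda$-translate of $B_0$, or starts at its endpoint.

We have $H_2(\R^3,E)=H_3(\R^3,E)=0$. So an integral 2-chain which avoids $z_0+\Lambda$ and has boundary in $E$ has well-defined linking numbers with the points of $z_0+\Lambda$. We view them as an element of the group ring $\Z[\Lambda]$.

Let $\mathfrak M$ be the group of 2-chains avoiding $z_0+\Lambda$, modulo those with boundary in $E$ and zero linking numbers. Translation by $e\in\Lambda$ acts on $\mathfrak M$, and we write it as $t^e$. The chains with boundary in $E$ give a submodule, which we regard as a subset of $\Z[\Lambda]$.

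For each move $T=(W,W')$ fix a homotopy realizing the equivalence. Lift it so that the part $B$ of $W$ is $B_0$. It sweeps out a 2-chain $D_T$ with
\[ \partial D_T=(t^{e(T)}-1)B_0 \quad\text{modulo chains in } E. \]
For a sequence of moves we set
\[ S(T_1,\dots,T_r)=\sum_{i=1}^r t^{e(T_1)+\dots+e(T_{i-1})}D_{T_i}\in\mathfrak M. \]
The next lemma shows that $S$ is concentrated on few values. We will contradict this by reordering the moves.

\begin{lemma}\label{conc}
For each $r$ there is a set $\mathcal F\subset\mathfrak M$ with $\#\mathcal F\le G^4$ and
\[ \eta^{\otimes r}\{S\in\mathcal F\}\ge(4\rho)^{-r}. \]
\end{lemma}

\begin{proof}
Define a Markov chain $\omega_1,\omega_1',\omega_2,\dots,\omega_r,\omega_r'$ as follows. The word $\omega_1$ has law $\PP$. We obtain $\omega_i'$ from $\omega_i$ by resampling conditionally on $(P,\la W\ra,Q)$. We obtain $\omega_{i+1}$ from $\omega_i'$ by resampling conditionally on $Y$. Let $T_i=(W(\omega_i),W(\omega_i'))$.

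\underline{Step 1} ($S$ is determined by $Y(\omega_1)$ and $Y(\omega_r')$). A trajectory gives a homotopy from $\omega_1$ to $\omega_r'$. The steps preserving $Y$ sweep out chains in $E$. The other steps together sweep out $t^xS(T_1,\dots,T_r)$, where $x\in\Lambda$ is determined by $Y(\omega_1)$.

Take two trajectories with the same initial and final values of $Y$. They can be joined at both ends by homotopies fixing $B$, which again sweep out chains in $E$. Lemma \ref{nolink}, applied to the resulting circle, shows that the two values of $S$ agree. So the set $\mathcal F$ of values of $S$ on trajectories has at most $G^4$ elements.

\underline{Step 2} (the trajectory stays in $\G$ with probability at least $4^{-r}$). This is the entropy form of the Blakley-Roy inequality \cite{br}. Run the same chain with $\PP(.\,|\,\G)$ in place of $\PP$. On trajectories in $\G$, its density with respect to the first chain is a product of $2r$ factors. One factor is $1/\PP(\G)$. The others have the form $1/\PP(\G\,|\,X)$, where $X$ is the variable kept fixed in a step.

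Each state of the new chain has law $\PP(.\,|\,\G)$, so each factor has mean at most $1/\PP(\G)\le2$. Hence the logarithm of the density has mean at most $2r\log2$. The probability in question is the mean of the inverse density, so the claim follows from Jensen's inequality.

\underline{Step 3.} Given the past, $W(\omega_i)$ has law $\PP(.\,|\,Y)$ for $i>1$, and $W(\omega_i')$ has law $\PP(.\,|\,\la W\ra)$. By (G1) and (G2), the probability of staying in $\G$ and making prescribed moves is at most $\rho^r\prod_i\eta(T_i)$. Summing over the sequences with $S\in\mathcal F$ proves the lemma.
\end{proof}

\begin{lemma}\label{area}
Let $T,T'$ be moves with shifts $e,e'$. Then $S(T,T')-S(T',T)$ lies in $\Z[\Lambda]$. The sum of its coefficients is $\det(e,e')$, up to a sign depending only on orientations.
\end{lemma}

\begin{proof}
The difference is $(1-t^{e'})D_T-(1-t^e)D_{T'}$, and its boundary lies in $E$. Suppose we replace $D_T$ by another chain with the same boundary modulo $E$. Then the linking numbers change by a multiple of $1-t^{e'}$, so their sum is unchanged. The same applies to $D_{T'}$.

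Write $B_0=B_1+\partial K$, where $B_1$ is a straight segment across the complement of $E$, modulo chains in $E$ and with everything in general position. Replace $D_T$ by $(t^e-1)K$ plus the flat strip between $B_1$ and $t^eB_1$, and likewise for $T'$. The terms containing $K$ cancel. What remains is the lateral boundary of a prism over the parallelogram spanned by $e,e'$. Counted with sign, this prism contains $\det(e,e')$ points of $z_0+\Lambda$.
\end{proof}

\subsection{The proof of theorem II}

\begin{proof}[Proof of theorem II]
We derive a contradiction from the assumption of this section. Choose constants $b$ and $q$ such that
\[ \sqrt{b!}\ge4(4\rho)^{2(b+1)}, \qquad G^8\zeta^{q/2}\to0 \quad (R\to\infty). \]
Set $r=q(b+1)$. We divide a sequence of $r$ moves into $q$ groups, each consisting of one \emph{leading} move followed by $b$ further moves. The group $(\mathfrak S_b)^q$ permutes the further moves within each group and preserves $\eta^{\otimes r}$. Let $\mathcal S=\{S\in\mathcal F\}$, with $\mathcal F$ from lemma \ref{conc}.

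\underline{Step 1} (choice of a permutation). By the Cauchy-Schwarz inequality, the average over $\pi$ of $\eta^{\otimes r}(\mathcal S\cap\pi^{-1}\mathcal S)$ is at least $(4\rho)^{-2r}$. The proportion of those $\pi$ which act non-trivially on fewer than $q/2$ groups is at most
\[ 2^q(b!)^{-q/2}\le\tfrac12(4\rho)^{-2r}. \]
So there is $\pi$, non-trivial exactly on a set $J$ of at least $q/2$ groups, with
\begin{equation}\label{lower}
\eta^{\otimes r}(\mathcal S\cap\pi^{-1}\mathcal S)\ge\tfrac12(4\rho)^{-2r}.
\end{equation}
The right hand side does not depend on $R$. For any sequence $\mathbf T$ of moves,
\begin{equation}\label{sum}
S(\pi\mathbf T)-S(\mathbf T)=\sum_{i\in J}t^{y_i}f_i .
\end{equation}
Here $f_i\in\Z[\Lambda]$ depends only on the $b$ further moves of group $i$. The vector $y_i$ is the sum of all shifts up to and including the leading move of that group. On $\mathcal S\cap\pi^{-1}\mathcal S$, the expression \eqref{sum} takes at most $G^8$ values.

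\underline{Step 2} (the $f_i$ are non-zero). By lemma \ref{area}, the sum of the coefficients of $f_i$ is, up to sign, $\sum\det(e_j,e_{j'})$. This sum runs over the pairs $j<j'$ inverted by $\pi$ in group $i$, and the $e_j$ now denote the shifts.

Fix an index $j$ occurring in an inversion. The sum has the form $\det(e_j,v)+v_0$, where $v$ and $v_0$ do not depend on $e_j$, and $v$ is a non-empty signed sum of other shifts. By \eqref{line}, $v=0$ on a set of measure at most $\zeta$. If $v\ne0$, the sum vanishes only when $e_j$ lies on a line. So all $f_i$, $i\in J$, are non-zero outside a set of measure $2q\zeta$.

\underline{Step 3} (the sum takes many values). Fix all non-leading moves, such that the $f_i$, $i\in J$, are non-zero. By \eqref{line}, the vector $(y_i)_{i\in J}$ takes each value on a set of leading moves of measure at most $\zeta^{\#J}$. Likewise, each difference $y_i-y_{i'}$, $i\neq i'$, takes each value with measure at most $\zeta$.

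Order $\Lambda$ lexicographically. Outside measure $q^2\zeta$, the largest exponents of the terms $t^{y_i}f_i$ are pairwise distinct. In that case, the largest exponent of \eqref{sum} comes from a single term. Once we know its index $i$, we can read off $y_i$, subtract the term and continue. So each value of \eqref{sum} arises from at most $q!$ such vectors $(y_i)_{i\in J}$. Altogether,
\[ \eta^{\otimes r}(\mathcal S\cap\pi^{-1}\mathcal S)\le(2q+q^2)\zeta+q!\,G^8\zeta^{q/2}\to0 . \]
This contradicts \eqref{lower}.
\end{proof}

\section{Invariant tori, proofs of theorems I and III}

\begin{lemma}\label{torus}
Let $F$ have polynomial growth, let $h$ be regular and $c=d\sigma(h)$. Then each point lies on a curve which is calibrated for all $c$-dominated functions. In particular, there is exactly one invariant torus $\TT_c$ of class $c$.
\end{lemma}

\begin{proof}
By theorem II, there are non-contractible loops through the point whose costs tend to $0$. These costs do not depend on $u$. Parametrise the loops by arc length, extend them periodically and lift them. Their lengths are bounded below, so their costs on each bounded time interval tend to $0$. A subsequence converges locally uniformly, and the limit is calibrated for every $u$.

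By proposition \ref{wkam}, we get an invariant torus, and $du$ is the same for all $u$. Every invariant torus of class $c$ comes from a $c$-dominated function, so it is unique.
\end{proof}

\begin{proof}[Proof of theorem I]
We pass to the Finsler metric $F$. Consider the set of $c\in\partial\BB$ for which some $c$-dominated function has calibrated curves through all points. It is closed by the Arzel\`a-Ascoli theorem. By lemma \ref{torus}, it contains $d\sigma(h)$ for all regular $h$.

Each exposed point of $\BB$ is the derivative of $\sigma$ at a point $h_0$ of differentiability. If $h_i\to h_0$ are regular, then $d\sigma(h_i)\to d\sigma(h_0)$ by convexity. So the set contains all exposed points. By Straszewicz's theorem (18.6 in \cite{rockafellar}), these are dense in the set of extreme points. Proposition \ref{wkam} gives the tori.

For the last claim, note that $c\mapsto c(h)$ attains its maximum $\sigma(h)$ on $\BB$ at an extreme point.
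\end{proof}

\begin{proof}[Proof of theorem III]
Now every $h\ne0$ is regular. So lemma \ref{torus} gives a unique torus $\TT_c$ for each $c\in\partial\BB$. By uniqueness and compactness, the vector $v_c(x)$ of $\TT_c$ over a point $x$ depends continuously on $c$.

Suppose $v_c(x)=v_{c'}(x)$, and let $\gamma$ be the lifted geodesic with this initial vector. Both $c(\gamma(t))$ and $c'(\gamma(t))$ equal $t+O(1)$. A limit point $h$ of $\gamma(t)/t$, $t\to\infty$, therefore satisfies $c(h)=c'(h)=\sigma(h)=1$. Hence $c=c'=d\sigma(h)$.

Thus $c\mapsto v_c(x)$ is a continuous injective map between 2-spheres, and it is onto by invariance of domain. So every geodesic is calibrated, hence minimal in $\R^3$, and there are no conjugate points. A Riemannian torus without conjugate points is flat, by the theorem of Burago and Ivanov \cite{bi}.
\end{proof}

\end{document}
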